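\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\renewcommand\labelenumi{\roman{enumi})}
\newcommand\R{\mathbf R}
\newcommand\Z{\mathbf Z}
\newcommand\N{\mathbf N}
\newcommand\PP{\mathbf P}
\newcommand\eps{\varepsilon}
\newcommand\dx{\mathrm d}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\Leb{Leb}

\title{Pesin's Formula for Random Dynamical Systems\\ with Non-Atomic Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The entropy of a random dynamical system is known to equal the sum of its positive Lyapunov exponents when the invariant measure, or the noise, has a density. We show that no density is needed. If a $C^2$ map of $\R^d$ is perturbed by additive noise with independent non-atomic coordinates, however singular, then every ergodic invariant probability measure with a logarithmic integrability property satisfies Pesin's formula and has the SRB property. No hyperbolicity, irreducibility or invertibility is assumed, and the statement is false for atomic noise. The general theorem allows degenerate and non-additive noise on a Hilbert space. We apply it to the two-dimensional Navier--Stokes equations forced in four modes by coefficients with arbitrary non-atomic laws on an interval.
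\end{abstract}

\section{Introduction}

A chaotic system magnifies small differences between initial conditions until they can be observed. The entropy is the rate at which information is revealed in this way, and the positive Lyapunov exponents are the rates of magnification. Ruelle \cite{Ru} showed that the entropy is at most the sum of these exponents, and Pesin \cite{Pe} that equality holds for smooth invariant measures. For a general invariant measure the inequality can be strict. By the work of Ledrappier, Strelcyn and Young \cite{LS,LY85}, equality characterizes the measures whose conditional measures on unstable manifolds are absolutely continuous, the SRB measures. It is usually very hard to decide whether a given dissipative system has one.

Noise removes this difficulty. Ledrappier and Young \cite{LY88} proved that independent random diffeomorphisms of a compact manifold satisfy Pesin's formula, and have the SRB property, whenever the invariant measure of the one-point motion is absolutely continuous (see also \cite{LQ,BY}). Biskamp \cite{Bi} proved the formula on $\R^d$ under the same hypothesis. Recently Lian, Liu, Lu and Zhang \cite{LLLZ} treated injective systems on Hilbert spaces, including the stochastic Navier--Stokes equations. They require the law of the noise to be continuous in total variation under a dense set of translations. In all of these works a density is given at the start, and the proof transports it to the invariant manifolds.

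In this article we show that the dynamics creates the density by itself. The simplest case of our result concerns the chain
\[
x_{n+1}=g(x_n)+\xi_n ,
\]
where $g$ is any $C^2$ map of $\R^d$ and the $\xi_n$ are independent and identically distributed, with independent coordinates. \emph{If no coordinate has a purely atomic law, then Pesin's formula and the SRB property hold for every ergodic invariant probability measure}, under a logarithmic integrability condition that is automatic for measures of compact support. The noise may live on a Cantor set of dimension zero. Zero exponents, multiple exponents and critical points are allowed. If all exponents are positive, the invariant measure is absolutely continuous although the transition probabilities may be singular. The general statement, Theorem \ref{thm:main}, holds on a Hilbert space and asks only that the linearized effect of the noise reaches all unstable directions.

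The earlier results on singular noise that are closest to ours come from measure rigidity. Brown and Rodriguez Hertz \cite{BRH} proved that a hyperbolic ergodic stationary measure of random surface diffeomorphisms is finitely supported, or SRB, or has a non-random stable direction. In higher dimensions there are results of Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFRH}, under non-integrability or uniform expansion hypotheses, and of B\'enard and Zhang \cite{BZ} near the conservative regime. These theorems allow finitely supported noise, which ours does not. In return they concern diffeomorphisms in finite dimension and need information on the derivative cocycle. For additive noise we need none.

Our proof uses the exponential drift of Benoist and Quint \cite{BQ} and Eskin and Mirzakhani \cite{EM}, which also underlies \cite{BRH,BEFRH}. We change one noise coordinate by a tiny amount and wait until the effect has a fixed small size. If both orbits are then at typical points, the conditional measures acquire an additional translation invariance. There are two main difficulties. The first is that the effect is dominated by the fastest direction. We therefore treat the exponents one at a time and absorb the faster directions into a shadowing orbit (Section \ref{sec:manifolds}). The second is that a non-atomic law need not have any scale at which it offers many pairs of nearby points. The waiting time then depends wildly on the noise, and one has to exclude that it systematically selects atypical moments. This is done in Section \ref{sec:stopping} by a bound on mutual information.

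Section \ref{sec:setting} contains the assumptions and the main theorem. The conditional measures are constructed in Section \ref{sec:partition} and shown to be absolutely continuous in Section \ref{sec:ac}. In Section \ref{sec:proof} we estimate the entropy from below and from above. Section \ref{sec:applications} contains the applications.

\section{Entropy and Lyapunov Exponents of Random Dynamical Systems}\label{sec:setting}

\subsection{Random Dynamical Systems}

Let $X$ be $\R^d$ or a separable real Hilbert space. The noise takes values in
\[
\Xi=\Xi_0\times\prod_{j\in J}I_j \qquad\text{and has the law}\qquad \nu=\nu_0\otimes\bigotimes_{j\in J}\nu_j .
\]
Here $\Xi_0$ is a Polish space, $J\neq\emptyset$ is finite or countable, the $I_j\subset\R$ are non-degenerate closed intervals, and $\nu_0,\nu_j$ are Borel probability measures. The coordinate of $\xi$ in $I_j$ is written $\xi^j$, and $\xi+se_j$ is obtained by adding $s$ to it. Let $f:\Xi\times X\to X$ be a Borel map and $f_\xi=f(\xi,\cdot)$. We fix a Borel probability measure $\mu$ on $X$ that is invariant (stationary), i.e.\ $\int (f_\xi)_*\mu\,\dx\nu(\xi)=\mu$, and ergodic.

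Let $Z$ be the set of orbits $z=(\xi_k,x_k)_{k\in\Z}$ with $x_{k+1}=f_{\xi_k}(x_k)$, and let $T$ be the shift. The stationary Markov chain defines an ergodic $T$-invariant probability $\PP$ on $Z$. The \emph{past} of $z$ is $z^-=((\xi_k)_{k<0},(x_k)_{k\le0})$. If $Z^-$ is the space of pasts and $\PP^-$ the law of $z^-$, then
\begin{equation}\label{eq:markov}
(Z,\PP)=(Z^-\times\Xi^\N,\ \PP^-\otimes\nu^\N).
\end{equation}

\begin{ass}\label{ass1}
For each $j\in J$ the map $f$ is $C^2$ as a function of $(\xi^j,x)$. There is a measurable $M_j\ge1$ with $\log M_j\in L^1(\nu\otimes\mu)$ such that $M_j(\xi,x)$ bounds the first and second derivatives of $(s,v)\mapsto f(\xi+se_j,x+v)$ on $\{|s|\le1,\ \xi^j+s\in I_j,\ |v|\le1\}$.
\end{ass}

Put $A_k=A_k(z)=Df_{\xi_k}(x_k)$ and $A_{k\to l}=A_{l-1}\cdots A_k$ for $k\le l$. Let $\|A\|_{\rm ic}$ be the infimum of all $t$ such that the image of the unit ball under $A$ is covered by finitely many balls of radius $t$.

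\begin{ass}\label{ass2}
Almost surely $\lim_n\frac1n\log\|A_{0\to n}\|_{\rm ic}<0$.
\end{ass}

This holds whenever the derivatives are compact operators, in particular on $\R^d$.

\subsection{Entropy}

For a finite Borel partition $\mathcal A$ of $X$ let $\mathcal A_0^{n-1}$ be the partition of $Z$ according to the elements of $\mathcal A$ visited by $x_0,\dots,x_{n-1}$. As in \cite{Ki,LQ,Bi}, the entropy of the system is
\[
h_\mu=\sup_{\mathcal A}h_\mu(\mathcal A),\qquad h_\mu(\mathcal A)=\lim_{n\to\infty}\frac1n H\big(\mathcal A_0^{n-1}\,\big|\,(\xi_k)_{k\ge0}\big).
\]

\subsection{Multiplicative Ergodic Theorem and Lyapunov Exponents}

We use the multiplicative ergodic theorem for operators that need not be invertible \cite{GTQ}, together with the usual tempered bounds (see \cite{DF}).

\begin{theorem}\label{thm:met}
Under Assumptions \ref{ass1} and \ref{ass2} there are $r\ge0$, numbers $\lambda_1>\dots>\lambda_r>\lambda_{r+1}=0$ and $\chi\in(0,1)$, and almost surely a measurable splitting
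\[
X=E_1(z)\oplus\dots\oplus E_{r+1}(z)\oplus F(z)
\]
with bounded projections $\pi_1,\dots,\pi_{r+1},\pi_F$ and the following properties. The dimensions $m_i=\dim E_i$ are finite and constant, and only $m_{r+1}$ may vanish. The operator $A_0$ maps $E_i(z)$ bijectively onto $E_i(Tz)$, and $F(z)$ into $F(Tz)$. For each $\eps>0$ there is a measurable $C\ge1$ with $C(T^{\pm1}z)\le e^\eps C(z)$ and
\[
\|A_{0\to n}\pi_i\|\le C(z)e^{\lambda_in+\eps|n|}\quad(n\in\Z),\qquad \|A_{0\to n}\pi_F\|\le C(z)e^{-\chi n}\quad(n\ge0).
\]
\end{theorem}

For $l<k$ the symbol $A_{k\to l}$ denotes the inverse of $A_{l\to k}$ on the spaces $E_i$. A projection is always taken at the time of the vector on which it acts. The function $C$ may be enlarged so as to dominate any function with integrable logarithm, such as $M_j(\xi_0,x_0)$. We write $E^u=E_1\oplus\dots\oplus E_r$ and $\pi^u=\pi_1+\dots+\pi_r$.

\subsection{Pesin's Formula}

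The direction in which the non-atomic part of the $j$th coordinate pushes the orbit is
\[
w_j(\xi,x)=\begin{cases}\partial f(\xi,x)/\partial\xi^j&\text{if }\nu_j(\{\xi^j\})=0,\\ 0&\text{otherwise.}\end{cases}
\]

\begin{ass}\label{ass3}
With positive probability, the vectors $\pi^uA_{k+1\to0}\,w_j(\xi_k,x_k)$, where $k<0$ and $j\in J$, span $E^u(z)$.
\end{ass}

This certainly holds if, with positive probability, the vectors $A_{k+1\to0}\,w_j(\xi_k,x_k)$ span a dense subspace of $X$. In that form it requires no knowledge of the exponents or of the splitting.

\begin{theorem}\label{thm:main}
Let Assumptions \ref{ass1}--\ref{ass3} hold.
\begin{enumerate}
\item Pesin's formula holds: $h_\mu=\sum_{i=1}^r m_i\lambda_i$.
\item If $r\ge1$, then $\PP$ is an SRB measure. More precisely, for almost every $z$ its conditional measure on the local unstable manifold of $z$ has a continuous positive density with respect to the volume of that manifold.
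\item If $r\ge1$, then $\mu$ vanishes on every Borel set of zero $(\dim E^u)$-dimensional Hausdorff measure.
\end{enumerate}
\end{theorem}

The proof is completed in Section \ref{sec:proof}. Since the maps need not be injective, unstable manifolds are sets of pasts. For diffeomorphisms they are the usual ones, and ii) is the SRB property of the sample measures in the sense of \cite{LY88}.

\begin{remark}
Atoms have to be excluded in the definition of $w_j$, even if the noise has full support. Consider $x_{n+1}=2x_n+\xi_n$ on $\R/\Z$. Let $\xi_n$ be a dyadic rational whose denominator has integrable logarithm, each dyadic rational having positive probability. The sum $x_0=\sum_{k\ge0}2^k\xi_{-k-1}$ almost surely has finitely many non-zero terms. Its law is ergodic, invariant and purely atomic. The entropy is $0$ and the exponent is $\log2$.
\end{remark}

\section{Local and Global Unstable Manifolds}\label{sec:manifolds}

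In Sections \ref{sec:manifolds}--\ref{sec:ac} we assume $r\ge1$. Put $\gamma=\frac1{40}\min_{i\le r}(\lambda_i-\lambda_{i+1})$ and $\eps=\gamma/100$. Fix $i\in\{1,\dots,r\}$ and $j\in J$, and write
\[
\lambda=\lambda_i,\qquad \sigma=\sigma_i=\lambda_i-4\gamma,\qquad E=E^i=E_1\oplus\dots\oplus E_i,\qquad \Pi=\Pi_i=\pi_1+\dots+\pi_i .
\]
Then $\lambda_{i+1}\le\sigma-36\gamma$ and $2\sigma\ge\lambda+32\gamma$. We enlarge $C$ so that $C(z)\ge M_j(\xi_0,x_0)$ and, for all $i$ and $n\ge0$,
\begin{equation}\label{eq:dich}
\|A_{0\to-n}\Pi\|\le Ce^{-(\lambda-\eps)n},\qquad \|A_{0\to n}(1-\Pi)\|\le Ce^{(\lambda_{i+1}+\eps)n}.
\end{equation}
We also take $C$ larger than a constant that depends only on the $\lambda_i$ and $m_i$, so that one extra power of $C$ absorbs the geometric series below. Orbits in an invariant set of full measure on which all this holds are called \emph{regular}. In this section $z$ is regular and $C$ is any number with $C\ge C(z)$.

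\subsection{Linear Estimates}

Let $\mathcal B$ be the Banach space of sequences $u=(u_k)_{k\le0}$ in $X$ with $\|u\|=\sup_k e^{\sigma|k|}|u_k|<\infty$. For $y\in E(z)$ and a sequence $(\phi_l)_{l<0}$ put
\[
(Ly)_k=A_{0\to k}y,\qquad (G\phi)_k=\sum_{l<k}A_{l+1\to k}(1-\Pi)\phi_l-\sum_{k\le l<0}A_{l+1\to k}\Pi\phi_l .
\]
Let $[u]$ be the class of a sequence $u$ modulo sequences that are $O(e^{-(\lambda+\gamma)|k|})$ as $k\to-\infty$. It depends only on the remote past of $u$. The map $y\mapsto[Ly]$ vanishes on $E^{i-1}(z)$ and is injective on $E_i(z)$. We call its image $Q(z)$, and identify $Q(z)$ with $E_i(z)$.

\begin{lemma}\label{lem:linear}
Consider the recursion $u_{k+1}=A_ku_k+\phi_k$, $k<0$.
\begin{enumerate}
\item Let $\lambda_{i+1}+\gamma\le a\le\lambda-\gamma$ and $|\phi_l|\le\beta e^{-(a+\gamma)|l|}$. Then $|(Ly)_k|\le C|y|e^{-a|k|}$ and $|(G\phi)_k|\le C^2\beta e^{-a|k|}$. The solutions with $u_k=O(e^{-a|k|})$ are exactly the sequences $Ly+G\phi$, and $y=\Pi u_0$.
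\item If $u\in\mathcal B$ is a solution and $\phi_l=O(e^{-(\lambda+2\gamma)|l|})$, then $[u]\in Q(z)$, and it corresponds to the vector
\begin{equation}\label{eq:class}
\pi_iu_0-\sum_{l<0}A_{l+1\to0}\,\pi_i\phi_l .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds in i) follow from \eqref{eq:dich} and $C(T^lz)\le Ce^{\eps|l|}$ by summing geometric series. To obtain the representation, solve for $\Pi u$ backwards from time $0$, and for $(1-\Pi)u$ forwards from time $l$. The term $A_{l\to k}(1-\Pi)u_l$ tends to $0$ as $l\to-\infty$.

For ii) let $y$ be the vector \eqref{eq:class} and $\tilde u=u-Ly$. The same computation gives
\[
(1-\Pi_{i-1})\tilde u_k=\sum_{l<k}A_{l+1\to k}(1-\Pi_{i-1})\phi_l,\qquad
\Pi_{i-1}\tilde u_k=A_{0\to k}\Pi_{i-1}u_0-\sum_{k\le l<0}A_{l+1\to k}\Pi_{i-1}\phi_l ,
\]
where $\Pi_0=0$. Both are $O(e^{-(\lambda+\gamma)|k|})$.
\end{proof}

\subsection{Local Unstable Manifolds}

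We construct the local manifold tangent to $E$ by Perron's method. At the same time we record how it reacts to a small change of the noise long ago. A \emph{modification} of $z$ is a pair $(n,s)$ with $n\ge1$, $\xi^j_{-n}+s\in I_j$ and
\begin{equation}\label{eq:admissible}
|s|\le e^{-(\sigma+2\gamma)n}.
\end{equation}
The modified noise has $\xi_{-n}+se_j$ in place of $\xi_{-n}$. The \emph{displacement} of the modification is
\[
b=s\,A_{1-n\to0}\,\pi_i\,\frac{\partial f}{\partial\xi^j}(\xi_{-n},x_{-n})\in E_i(z).
\]
Since $\sigma+2\gamma<\lambda$, the displacement need not be small.

\begin{lemma}\label{lem:plaque}
Let $R=C^{-10}$ and $B=\{y\in E(z):|y|\le R\}$.
\begin{enumerate}
\item There is a $C^1$ map $v:B\to\mathcal B$ with $\Pi v_0(y)=y$ and $\|Dv\|\le2C$ such that $(x_k+v_k(y))_{k\le0}$ is an orbit for the noise of $z$. Every orbit $x+u$ for this noise with $\|u\|\le R/C$ is of this form.
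\item The class $\Phi(y)=[v(y)]\in E_i(z)$ is a $C^1$ function of $y$. The limit
\[
\rho(y)=\lim_{k\to-\infty}\det\big(A_{k\to0}\Pi Dv_k(y)\big)
\]
exists and is continuous and positive.
\item We have $v(0)=0$, and each of $\|Dv(y)-L\|$, $\|D\Phi(y)-\pi_i\|$ and $|\log\rho(y)|$ is at most $C^6|y|$.
\item For a modification with $n\ge n_0(C)$, statements i) and ii) hold for the modified noise, with maps $v',\Phi',\rho'$. As $n\to\infty$,
\[
\|v'-v\|_{C^1}+\|\Phi'+b-\Phi\|_{C^1}+\|\rho'-\rho\|_{C^0}\longrightarrow0
\]
at a rate that depends only on $C$.
\end{enumerate}
\end{lemma}

The sets of pasts parametrized by $v$ and $v'$ are called the \emph{plaque} and the \emph{modified plaque} of $z$. By iv) the two plaques are almost the same, but the coordinate $\Phi$ is shifted by $b$.

\begin{proof}
Let $N_k(v)=f_{\xi_k}(x_k+v)-x_{k+1}-A_kv$. Then $N_k$ and $DN_k$ vanish at $0$, and $DN_k$ has Lipschitz constant $Ce^{\eps|k|}$ on the unit ball. By Lemma \ref{lem:linear} the orbits in question are the solutions of $v=Ly+GN(v)$. On the unit ball of $\mathcal B$ the map $GN$ is $C^1$, and its derivative is $C^3$-Lipschitz and vanishes at $0$. The contraction principle on the ball of radius $C^{-4}$ gives i), $v(0)=0$ and the bound for $Dv-L$.

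For the modified noise we add to $N_{-n}$ the term
\[
\Delta(v)=f(\xi_{-n}+se_j,x_{-n}+v)-f(\xi_{-n},x_{-n}+v).
\]
With $w=\partial f(\xi_{-n},x_{-n})/\partial\xi^j$ it satisfies
\begin{equation}\label{eq:Delta}
|\Delta|,\ \|D\Delta\|\le Ce^{\eps n}|s|,\qquad |\Delta(v)-sw|\le Ce^{\eps n}|s|(|s|+|v|).
\end{equation}
By \eqref{eq:admissible} this changes $GN$ by $O(e^{-(\gamma-\eps)n})$ in $C^1$. Hence i) holds for the modified noise, and $v'-v\to0$ in $C^1$.

The rest of the proof treats both cases together. Terms $o(1)$ occur only in the modified case. Let $A_k+B_k$ be the derivative of the $k$th map at $x_k+v_k(y)$. Then
\begin{equation}\label{eq:B}
\|B_k\|\le(2C^2|y|+o(1))\,e^{-(\sigma-\eps)|k|}\le C^{-7}e^{-(\sigma-\eps)|k|}.
\end{equation}
Every $u$ in the range of $Dv(y)$ solves $u_{k+1}=(A_k+B_k)u_k$. Apply Lemma \ref{lem:linear} at $T^kz$ to the sequence $u^{(k)}=(u_{k+l})_{l\le0}$. This gives $\|u^{(k)}\|\le2Ce^{\eps|k|}|\Pi u_k|$, and then
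\[
|(1-\Pi)u_k|\le2C^{-4}e^{-(\sigma-4\eps)|k|}\,|\Pi u_k| .
\]
So $\Pi u_k=0$ forces $u_k=0$ and hence $u_0=0$. Thus $\Pi Dv_k(y)$ is invertible, and
\[
\Pi Dv_{k+1}=A_k(1+\Theta_k)\Pi Dv_k\qquad\text{with}\qquad \|\Theta_k\|\le2Ce^{\eps|k|}\|B_k\| .
\]
Therefore $\rho=\prod_{k<0}\det(1+\Theta_k)^{-1}$. By \eqref{eq:B} the product converges uniformly in $y$, $n$ and $s$, and the bound for $\log\rho$ follows. Each partial product is a continuous function of $Dv(y)$, so $\rho'-\rho\to0$.

Finally \eqref{eq:class} gives
\[
\Phi(y)=\pi_iy-\sum_{l<0}A_{l+1\to0}\,\pi_iN_l(v_l(y)).
\]
The terms and their derivatives are $O(e^{(\lambda+3\eps-2\sigma)|l|})$, and \eqref{eq:B} yields the bound for $D\Phi$. For $\Phi'$ we have the same formula with $v'$ in place of $v$, and the additional term $-A_{1-n\to0}\pi_i\Delta(v'_{-n}(y))$. By \eqref{eq:Delta} this term differs from the constant $-b$ by $O(e^{(2\gamma+3\eps-\sigma)n})$ in $C^1$.
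\end{proof}

\subsection{Global Unstable Manifolds and Their Volumes}

For pasts $p,p'$ with the same noise and with positions $x,x'$, put $d(p,p')=\|x-x'\|$. Put $d(p,p')=\infty$ if the noises differ. The \emph{leaf} of $p$ is the metric space
\[
W^i(p)=\{p'\in Z^-:d(p,p')<\infty\}.
\]
We set $W^0(p)=\{p\}$. The leaf $W^r$ is the unstable manifold, and the other leaves are the strong unstable manifolds used in \cite{LY85}. The local unstable manifold of $z$ is its plaque for $i=r$, embedded in $X$ by the position at time $0$.

For $k<0$, truncation at time $k$ is a homeomorphism of $W^i(z^-)$ onto $W^i((T^kz)^-)$. Its inverse continues an orbit with the given noise. We use it to identify the two leaves. Truncation contracts $d$ at least by the factor $e^{-\sigma|k|}$, while the radii of the plaques decrease only like $e^{-10\eps|k|}$. So every bounded subset of the leaf lies in the plaque of $T^kz$ for all $k$ close to $-\infty$. In particular the leaf is a separable manifold whose bounded sets are relatively compact.

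For $p'\in W^i(z^-)$ put $\Phi_z(p')=[x'-x]$. By Lemma \ref{lem:linear} ii) this belongs to $Q(z)$. Let $z'$ be a regular orbit whose past lies on this leaf, with any future. The same lemma, applied to solutions of the linearized equation along $z'$, shows that
\begin{equation}\label{eq:affine}
Q(z')=Q(z),\qquad\text{and clearly}\qquad \Phi_{z'}=\Phi_z-\Phi_z(z'^-).
\end{equation}

Let $\kappa$ be a Radon measure on $E_i(z)$. On the plaque, $\Psi(y)=(1-\pi_i)y+\Phi(y)$ is a $C^1$ diffeomorphism onto its image, with $\|D\Psi-1\|\le C^{-4}$. The pullback of $\kappa$ by the submersion $\Phi$ is the measure $\Phi^*\kappa$ given by
\begin{equation}\label{eq:pullback}
\int\varphi\,\dx\Phi^*\kappa=\iint\frac{\varphi}{|\det D\Psi|}\big(\Psi^{-1}(u+h)\big)\,\dx u\,\dx\kappa(h),\qquad u\in E^{i-1}(z).
\end{equation}
Here $\dx u$ is normalized by $\dx u\,\dx h=\dx y$. If $\kappa=g\,\dx h$, then $\Phi^*\kappa=g\circ\Phi\,\dx y$. The pullback depends vaguely continuously on $\kappa$ and on $\Phi\in C^1$. By approximation, it therefore transforms under $C^1$ changes of coordinates as it does when $\kappa$ has a density.

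\begin{definition}
A non-zero measure on a leaf $W^i$ is \emph{flat} if the following holds for every bounded Borel set $D$. The image of its restriction to $D$ under $p'\mapsto x'_k$ has density $c_k(1+o(1))$, uniformly as $k\to-\infty$, with respect to $(\dim E^i)$-dimensional Hausdorff measure on the image of $D$. Here the $c_k$ are positive constants.
\end{definition}

The map $p'\mapsto x_k'$ is eventually injective on $D$, so any two flat measures on the leaf are proportional.

\begin{lemma}\label{lem:Omega}
For every Radon measure $\kappa$ on $E_i(z)$ there is a Radon measure $\Omega_z[\kappa]=\int\Omega_z[\delta_h]\,\dx\kappa(h)$ on $W^i(z^-)$ with the following properties.
\begin{enumerate}
\item On the plaque it equals $\rho\,\Phi^*\kappa$. It determines $\kappa$. It is a multiple of $\Omega_{Tz}[(A_0)_*\kappa]$, with a factor that does not depend on $\kappa$.
\item If it is truncated at time $-n$ and continued with the noise of a modification $(n,s)$, then on the modified plaque it equals $\rho'\,\Phi'^*\kappa$.
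\item $\Omega_z[\Leb]$ is flat.
\item The fibres of $\Phi_z$ are $W^{i-1}$-leaves, and $\Omega_z[\delta_h]$ is a flat measure on the leaf $\Phi_z^{-1}(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k$ close to $-\infty$, the map $\psi_k(y)=\Pi v_k(y)$ sends $B$ into the parameter ball of the plaque of $T^kz$. It is injective by the uniqueness in Lemma \ref{lem:plaque} i), and we have seen that its derivative is invertible. The definitions give
\[
\rho(y)=\rho_{T^kz}(\psi_ky)\,\det(A_{k\to0}D\psi_k(y)),\qquad \Phi(y)=A_{k\to0}\,\Phi_{T^kz}(\psi_ky).
\]
Hence $\psi_k$ carries $\rho\,\Phi^*\kappa$ to a constant multiple of $\rho_{T^kz}\Phi_{T^kz}^*\big((A_{0\to k})_*\kappa\big)$. The constant depends only on $A_{0\to k}$. So these measures patch together, which gives i). They determine $\kappa$ because the images under $\Phi_z$ of the plaques of the $T^kz$ exhaust $E_i(z)$. For $k$ close to $-\infty$ the two identities also hold with $v',\rho',\Phi'$ in place of $v,\rho,\Phi$, since the noise before time $k$ is unchanged. This gives ii).

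In the plaque of $T^kz$ a bounded set has parameters $|y|=O(e^{-(\sigma-\eps)|k|})$. There the three quantities in Lemma \ref{lem:plaque} iii) tend to $0$. With \eqref{eq:pullback} this proves the flatness in iii) and iv).

It remains to identify the fibres. For $i=1$ the map $\Phi=\Psi$ is injective on each plaque. Let $i>1$, and let $u$ be the difference of the positions of two points of the leaf. If they lie on one $W^{i-1}$-leaf, then $[u]=0$. Conversely let $u_k=O(e^{-a|k|})$ with $\lambda+\gamma\le a<\sigma_{i-1}$. Then $u_{k+1}-A_ku_k=O(e^{-(a+\sigma-\eps)|k|})$. Lemma \ref{lem:linear} i), for the index $i-1$, improves $a$ to $\min(a+\gamma,\sigma_{i-1})$. After finitely many steps we reach $\sigma_{i-1}$.
\end{proof}

\section{Construction of the Partition}\label{sec:partition}

The following construction is that of Ledrappier and Strelcyn \cite{LS}. We include it because we assume neither injectivity nor compactness.

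\begin{proposition}\label{prop:partition}
There is a measurable partition $\eta=\eta^i$ of $Z$ with the following properties.
\begin{enumerate}
\item In the decomposition \eqref{eq:markov}, $\eta(z)=\eta^-(z^-)\times\{(\xi_k)_{k\ge0}\}$ for a partition $\eta^-$ of $Z^-$.
\item $T\eta$ is coarser than $\eta$.
\item For almost every $p$, the atom $\eta^-(p)$ is a bounded neighbourhood of $p$ in $W^i(p)$.
\item For almost every $z$, each bounded subset of $W^i(z^-)$ is contained in the set of pasts of $(T^n\eta)(z)$ for large $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $C$ large and put $R_1=C^{-11}$ and $t_0=R_1/(32C^2)$. Choose $x_*\in X$ and a compact set $\Lambda\subset Z^-$ of positive measure that consists of pasts of regular orbits with $C(z)\le C$ and $|x_0-x_*|<t_0$. For $t\in(t_0,2t_0)$ and $p\in\Lambda$ let
\[
D(p)=\{p':d(p,p')\le R_1,\ |x_0'-x_*|<t\}.
\]
On the $R_1$-ball around $p$, Lemma \ref{lem:plaque} gives $d(p',p'')\le2C^2|x_0'-x_0''|$. So $D(p)$ has diameter at most $R_1/4$, and two such sets are equal or disjoint. Let $\beta$ be the partition of $Z^-$ into these sets and the complement of their union. Its elements are the level sets of the Borel map from $p'$ to the compact set $\{p\in\Lambda:p'\in D(p)\}$, so it is measurable. Two pasts at distance at most $R_1/2$ lie in the same element of $\beta$ if their positions at time $0$ are on the same side of the sphere $|x-x_*|=t$.

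Let $z$ and $z'$ lie in the same atom of $\eta$ if they have the same noise and, for all $n\ge0$, the pasts of $T^{-n}z$ and $T^{-n}z'$ lie in the same element of $\beta$. Then i) and ii) hold. Almost every atom is a bounded subset of a leaf, since $(T^{-n}z)^-\in\Lambda$ for some $n$. By Fubini's theorem we may choose $t$ with
\[
\sum_n\mu\big\{x:\big||x-x_*|-t\big|\le e^{-\sigma n}\big\}<\infty .
\]
Then $\inf_ne^{\sigma n}\big||x_{-n}-x_*|-t\big|>0$ almost surely, and iii) follows. Finally there is $c>0$ such that, for infinitely many $n$, the atom of $(T^{-n}z)^-$ contains the ball of radius $c$ around that point. For such $n$ the atom $(T^n\eta)(z)$ contains the ball of radius $ce^{\sigma n}$.
\end{proof}

Up to a null set, an atom of $T^n\eta$ contains only countably many atoms of $\eta$, because these have interior points. So the conditional measures of $\PP$ on the atoms $(T^n\eta)(z)$, $n\ge0$, are the normalized restrictions of one measure on the leaf. By \eqref{eq:markov} and i), this measure depends only on $p=z^-$. We call it $\mu^i_p$ and normalize it by $\mu^i_p(\eta^-(p))=1$. There is an invariant set $Z_0$ of regular orbits, of full measure, such that for $z,z'\in Z_0$:
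\begin{itemize}
\item[(M1)] $\mu^i_{z^-}$ is finite on bounded sets, and $z^-$ belongs to its support;
\item[(M2)] $\mu^i_{z^-}$ and $\mu^i_{z'^-}$ are proportional if $z^-$ and $z'^-$ lie on the same leaf;
\item[(M3)] continuation with $\xi_0$ maps $\mu^i_{z^-}$ to a multiple of $\mu^i_{(Tz)^-}$.
\end{itemize}
We will remove further invariant null sets from $Z_0$ without comment.

\section{Distribution of Stopping Times}\label{sec:stopping}

This section is independent of the previous two. Let $A:Z\to GL(d,\R)$ be any measurable map with
\[
e^a|v|\le|A(z)v|\le e^{a'}|v|\qquad\text{for some }0<a\le a',
\]
and let $A^n(z)$, $n\in\Z$, be its cocycle. Let $w:Z\to\R^d$ be measurable. For $w(z)\ne0$ and $\ell\in\R$ put
\[
\tau(z,\ell)=\min\{n\in\Z:|A^n(z)w(z)|\ge e^\ell\}.
\]

\begin{proposition}\label{prop:stop}
For every $\alpha>0$ there is $\alpha'>0$ such that
\[
\PP\big\{z:w(z)\ne0,\ T^{\tau(z,\ell(\xi_0))}z\in B\big\}<\alpha
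\]
for all measurable $B\subset Z$ with $\PP(B)<\alpha'$ and all Borel functions $\ell:\Xi\to\R$.
\end{proposition}

The uniformity in the function $\ell$ is what will allow arbitrary non-atomic laws. We need two lemmas. The first says that a process with finitely many states carries only a bounded amount of information about $\xi_0$.

\begin{lemma}\label{lem:info}
Let $(\xi_n,\zeta_n)_{n\in\Z}$ be stationary, with independent $\xi_n$, and let $\zeta_n$ take at most $N$ values. Then the mutual information of $\xi_0$ and $\zeta=(\zeta_n)_{n\in\Z}$ is at most $\log N$. Consequently the law of $(\xi_0,\zeta)$ is absolutely continuous with respect to the product $\PP_\otimes$ of its marginals. It gives an event $\mathcal E$ probability at most $\log(2N)/\log(1/\PP_\otimes(\mathcal E))$.
\end{lemma}

\begin{proof}
By stationarity and independence,
\[
n\,I(\xi_0;\zeta_{-k},\dots,\zeta_k)\le I(\xi_1,\dots,\xi_n;\zeta_{1-k},\dots,\zeta_{n+k})\le(n+2k)\log N .
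\]
Let $n\to\infty$ and then $k\to\infty$. The last claim follows by restricting the relative entropy to the partition $\{\mathcal E,\mathcal E^c\}$.
\end{proof}

The second lemma replaces the growth of a vector by the growth of an operator norm, for levels that are constant along orbits. Let $T$ be an invertible measure preserving map of a standard probability space $(Y,m)$, not necessarily ergodic. Let $\tilde A$ be a cocycle over it with
\begin{equation}\label{eq:coarse}
K^{-1}e^{an}|v|\le|\tilde A^n(y)v|\le Ke^{a'n}|v|\qquad(n\ge0).
\end{equation}
A \emph{family} is a measurable assignment of finite sets $\mathcal V(y)$ of non-zero subspaces of $\R^d$, possibly empty and of bounded cardinality, with $\tilde A(y)\mathcal V(y)=\mathcal V(Ty)$. For a $T$-invariant function $\ell$ on $Y$ put
\[
t_\ell(y,V)=\min\{n\in\Z:\|\tilde A^n(y)|_V\|\ge e^{\ell(y)}\},\qquad
\mathsf n_\ell(y,V)(v)=e^{-\ell(y)}|\tilde A^{t_\ell(y,V)}(y)v|\quad(v\in V).
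\]

\begin{lemma}\label{lem:family}
Let $(y,w)$ be a random element of $Y\times(\R^d\setminus\{0\})$ such that the law of $y$ is absolutely continuous with respect to $m$. For every $\alpha>0$ there are a family $\mathcal V$ and $\theta>0$ with the following property. For every invariant $\ell$, with probability at least $1-\alpha$, some $V\in\mathcal V(y)$ contains $w$ and satisfies $\theta\le\mathsf n_\ell(y,V)(w)\le1/\theta$.
\end{lemma}

\begin{proof}
By \eqref{eq:coarse}, the maximum of $\mathsf n_\ell(y,V)$ on the unit sphere of $V$ lies between $1$ and a constant. This settles the upper bound.

Let $\mathcal G_k$ be the essential union of the events $\{w\in\bigcup\mathcal V(y)\}$ over all families of subspaces of dimension at most $k$. Then $\mathcal G_0$ is null and $\mathcal G_d$ is certain. An essential union is a countable union, and finite unions of families are families. So it suffices to prove, for each family $\mathcal V$ of $k$-dimensional subspaces, that the probability of
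\begin{equation}\label{eq:bad}
\mathcal G_{k-1}^c\cap\{\text{some }V\in\mathcal V(y)\text{ contains }w\text{ and has }\mathsf n_\ell(y,V)(w)<\theta\}
\end{equation}
tends to $0$ with $\theta$, uniformly in $\ell$. Suppose that it stays bounded below along sequences $\ell_q$ and $\theta_q\to0$.

Let $\hat Y=\{(y,V):V\in\mathcal V(y)\}$, with the finite measure given by $m$ and counting measure. It is preserved by $\hat T(y,V)=(Ty,\tilde A(y)V)$. Since $\ell$ is invariant, \eqref{eq:coarse} shows that $t_\ell\circ\hat T-t_\ell$ is bounded. Hence
\begin{equation}\label{eq:quasi}
K_1^{-1}\,\mathsf n_\ell(\hat y)\le\mathsf n_\ell(\hat T\hat y)\circ\tilde A(y)\le K_1\,\mathsf n_\ell(\hat y),
\end{equation}
with $K_1$ independent of $\ell$. Extend these norms to $\R^d$ by orthogonal projection onto $V$, so that they lie in one compact set of seminorms. Along a subsequence, the pairs $(\mathsf n_{\ell_q}(\hat y),\mathsf n_{\ell_q}(\hat T\hat y))$ converge as Young measures, that is, against dominated test functions that are measurable in $\hat y$ and continuous in the seminorms. The limit gives, for each $\hat y=(y,V)$, a random pair $(\mathsf n,\mathsf n')$. The seminorm $\mathsf n$ does not vanish identically on $V$. The law of $\mathsf n'$ at $\hat y$ is the law of $\mathsf n$ at $\hat T\hat y$, and \eqref{eq:quasi} holds for the pair.

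Let $\vartheta_y$ be the sum over $V\in\mathcal V(y)$ of the laws of $V\cap\ker\mathsf n$. These are measures of bounded mass on the subspaces of dimension less than $k$, and $\tilde A(y)_*\vartheta_y=\vartheta_{Ty}$. The \emph{weight} of a subspace $U$ is $\vartheta_y\{U':U'\supset U\}$, and $U$ is \emph{heavy} if its weight is positive. Passing to the limit in \eqref{eq:bad}, we find that the line $\R w$ is heavy on a part of $\mathcal G_{k-1}^c$ of positive probability.

We finish with an argument going back to Furstenberg \cite{Fu}. The sum of two distinct maximal heavy subspaces is not heavy. So the weights of the maximal heavy subspaces add up to at most the mass of $\vartheta_y$. For each $q$, those that are non-zero and have weight at least $1/q$ therefore form a family, of dimension less than $k$. Every heavy line is contained in a member of one of these families. This contradicts the definition of $\mathcal G_{k-1}$.
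\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stop}]
We may assume that $\PP(w\ne0)>0$.

\emph{Step 1: a cocycle with finitely many values.} The group $SL(d,\R)$ has a discrete subgroup with compact quotient \cite{Bo}. Hence $GL(d,\R)$ has one too, say $\mathcal L$. The skew product $(z,g\mathcal L)\mapsto(Tz,A(z)g\mathcal L)$ has compact fibres, so it has an invariant probability that projects to $\PP$. We work on this extension and keep the letters $T$ and $\PP$. Let $g_n$ represent the fibre coordinate at time $n$ in a relatively compact Borel fundamental domain. Then
\[
\tilde A_n=g_{n+1}^{-1}A(T^nz)g_n
\]
is a stationary process with values in a finite subset of $\mathcal L$, of cardinality $N$ say. Its products satisfy \eqref{eq:coarse}. With $\tilde w=g_0^{-1}w$, the ratio $|A^nw|/|\tilde A^n\tilde w|$ is bounded above and below.

\emph{Step 2: reduction to operator norms.} Let $Y$ be the product of $\Xi$ with the path space of $(\tilde A_n)$. Let $m$ be the product of $\nu$ with the law of this process. Let $T$ act by the identity on $\Xi$ and by the shift on the paths. Every function $\ell$ on $\Xi$ is then invariant. By Lemma \ref{lem:info}, the law of $y=(\xi_0,(\tilde A_n)_{n\in\Z})$ is absolutely continuous with respect to $m$. Apply Lemma \ref{lem:family} to $(y,\tilde w)$, conditioned on $w\neq0$. We obtain a family $\mathcal V$ and a number $k_0$, both independent of $\ell$, with the following property. On $\{w\ne0\}$, outside an event of probability $\alpha/2$,
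\[
|\tau(z,\ell(\xi_0))-t_\ell(y,V)|\le k_0\qquad\text{for some }V\in\mathcal V(y).
\]
Put $B'=\bigcup_{|k|\le k_0}T^kB$. It remains to bound the probability of
\[
\mathcal E=\{T^{t_\ell(y,V)}z\in B'\text{ for some }V\in\mathcal V(y)\}.
\]

\emph{Step 3: decoupling.} The event $\mathcal E$ is determined by $\xi_0$ and the process $\zeta_n=(\tilde A_n,1_{B'}(T^nz))$, which has at most $2N$ states. We first estimate it under $\PP_\otimes$. This measure is invariant under the map that shifts $\zeta$ and fixes $\xi_0$.

Fix $\hat y\in\hat Y$ and write $\hat T^{-n}\hat y=(y_{-n},V_{-n})$. By \eqref{eq:coarse}, the norm $\|\tilde A^n(y_{-n})|_{V_{-n}}\|$ grows at least by the factor $K^{-1}e^{ak}$ when $n$ is increased by $k$. If $t_\ell(\hat T^{-n}\hat y)=n$, this norm is comparable to $e^\ell$. So this happens only for a bounded number of $n$. Summing over the value $n$ of $t_\ell$ and shifting by $n$, we obtain
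\[
\PP_\otimes(\mathcal E)\le K_2\,\PP(B'),
\]
with $K_2$ independent of $\ell$ and $B$. For small $\alpha'$, Lemma \ref{lem:info} now gives
\[
\PP(\mathcal E)\le\frac{\log(4N)}{-\log\big(K_2(2k_0+1)\alpha'\big)}<\frac\alpha2 .\qedhere
\]
\end{proof}

\section{Absolute Continuity of Conditional Measures}\label{sec:ac}

\begin{theorem}\label{thm:flat}
Under Assumptions \ref{ass1}--\ref{ass3}, the measure $\mu^i_p$ is flat for $1\le i\le r$ and almost every $p$.
\end{theorem}

We argue by induction on $i$ and return to the notation of Section \ref{sec:manifolds}. For $i=0$ let $\eta^0$ be the partition into points and $\mu^0_p=\delta_p$, which is flat. From now on we assume that the measures $\mu^{i-1}_p$ are flat.

\subsection{The Transverse Measure}

\begin{lemma}\label{lem:kappa}
For almost every $z$ there is a Radon measure $\kappa_z$ on $E_i(z)=Q(z)$, with $0$ in its support, such that $\mu^i_{z^-}=\Omega_z[\kappa_z]$. Let $S(z)$ be the set of $h\in E_i(z)$ for which the translate of $\kappa_z$ by $h$ is proportional to $\kappa_z$. Then, for $z,z'\in Z_0$:
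\begin{enumerate}
\item $(A_0)_*\kappa_z$ is proportional to $\kappa_{Tz}$, and $A_0S(z)=S(Tz)$;
\item $S(z)$ is a linear subspace, and $\kappa_z$ is invariant under its translations;
\item $S(z')=S(z)$ as subsets of $Q(z)$ if $z^-$ and $z'^-$ lie on the same leaf.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $n\ge0$ and let $D$ be the set of pasts of $(T^n\eta^i)(z)$. An atom of $T^l\eta^{i-1}$ lies in one $W^i$-leaf, so up to a null set it meets only countably many atoms of $T^n\eta^i$. The conditional measures for $T^n\eta^i\vee T^l\eta^{i-1}$ are therefore normalized restrictions of the measures $\mu^{i-1}$. By the induction hypothesis and Lemma \ref{lem:Omega} iv), they are normalized restrictions of the measures $\Omega_z[\delta_h]$. As $l\to\infty$ the atoms increase to the sets $D\cap\Phi_z^{-1}(h)$, which have finite $\Omega_z[\delta_h]$-measure. In the limit we find that $\mu^i_{z^-}$ agrees on $D$ with $\Omega_z[\kappa_D]$, where
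\[
\dx\kappa_D(h)=\Omega_z[\delta_h](D)^{-1}\,\dx(\Phi_z)_*(\mu^i_{z^-}|_D)(h).
\]
As $n$ grows, these measures are consistent on the sets $\{h:\Omega_z[\delta_h](D)>0\}$. By Proposition \ref{prop:partition} iv), $\Omega_z[\delta_h](D)$ is eventually bounded below on any compact set of $h$. So they define a Radon measure $\kappa_z$. Its support contains $0$ by (M1). Statement i) follows from (M3) and Lemma \ref{lem:Omega} i).

For ii) we use the recurrence argument of \cite{KS}. The set $S(z)$ is a closed subgroup. Let $S^0(z)$ be its identity component. If $S\ne S^0$, the distance from $S\setminus S^0$ to $S^0$ is positive and finite. By i) it tends to $0$ along $T^{-n}z$, which contradicts Poincar\'e recurrence. So $S(z)$ is a subspace. The logarithm of the factor of proportionality is a linear functional on $S(z)$. By i) its norm tends to $0$ along $T^nz$, so it vanishes, again by recurrence.

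For iii), the measures $\Omega_z[\Leb]$ and $\Omega_{z'}[\Leb]$ are flat and hence proportional. Their disintegrations $h\mapsto\Omega[\delta_h]$ are vaguely continuous. By \eqref{eq:affine} they therefore agree for every $h$, up to a translation in $h$ and one constant factor. By (M2), $\kappa_{z'}$ is then proportional to a translate of $\kappa_z$.
\end{proof}

The dimension of $S$ is constant by ergodicity. If $S=E_i$, then $\kappa_z$ is a multiple of Lebesgue measure, $\mu^i$ is flat, and the induction step is complete. For the rest of the section we suppose that $S\ne E_i$, and we derive a contradiction.

\subsection{The Response to the Noise}

By Assumption \ref{ass3} and the invariance of $S$, there is $j\in J$ such that, with $w(z)=w_j(\xi_0,x_0)$, the set
\[
\Gamma_*=\{z\in Z_0:\pi_iw(z)\notin S(Tz)\}
\]
has positive measure. We use this $j$ in Section \ref{sec:manifolds}. This affects the function $C$, but not the leaves or the measures on them. Put $U=E^{i-1}\oplus S$ and
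\[
a_n(z)=\dist\big(A_{1\to n}\Pi w(z),\,U(T^nz)\big).
\]
Thus $a_n$ measures the part of the response to the noise at time $0$ that points in new directions. We show that it is almost the same for an orbit that shadows $z$ until time $n$. No bound on $C(T^nz')$ is needed.

\begin{lemma}\label{lem:compare}
For every $C_0$ there is $K_0$ such that the following holds for large $n$. Let $z,z'\in Z_0$ with $C(T^nz)\le C_0$. Suppose that the past of $T^nz'$ lies in the modified plaque of $T^nz$ for a modification $(n,s)$, where $s=0$ is allowed. Suppose that neither $\xi_0^j$ nor $\xi_0^j+s$ is an atom of $\nu_j$. Then
\[
a_n(z')\le K_0\big(a_n(z)+C(z')^2e^{\sigma n}\big),\qquad a_n(z)\le K_0\big(a_n(z')+C(z')^2e^{\sigma n}\big).
\]
\end{lemma}

\begin{proof}
Primes refer to $z'$, and implied constants depend only on $C_0$. The pasts $z^-$ and $z'^-$ lie on one leaf, so they have the same $Q$ and the same $S$. Call $u$ \emph{tangent} to $z$ if $u_{k+1}=A_ku_k$ and $u_k=O(e^{-\sigma|k|})$ as $k\to-\infty$. For $c\in Q$ let
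\[
|c|_z=\inf\{|u_n|:u\text{ tangent to }z,\ [u]\in c+S\}.
\]
Then $a_n(z)=|c(z)|_z$, where $c(z)$ is the class of $(A_{1\to k}\Pi w(z))_k$. The same holds for $z'$.

Let $y$ be the parameter of $T^nz'$ in the modified plaque. With time $n$ as the last time, the sequences tangent to $z$ and to $z'$ are $Lh$ and $Dv'(y)h$, for $h\in E(T^nz)$. Their last terms have norm comparable to $|h|$. Their classes are $\pi_ih$ and $D\Phi'(y)h=\pi_iMh$, where $M=1-\pi_i+D\Phi'(y)$ is within $1/2$ of the identity. So the seminorms $|\cdot|_z$ and $|\cdot|_{z'}$ are comparable.

It remains to show that $|c(z')-c(z)|_z=O(C(z')^2e^{\sigma n})$. Put
\[
u_k=-A'_{1\to k}\Pi'w(z')\quad(k\le0),\qquad u_k=A'_{1\to k}(1-\Pi')w(z')\quad(k\ge1).
\]
Then $[u]=-c(z')$, and $|u_k|=O(C(z')^2e^{\sigma k})$ for all $k\in\Z$. Moreover
\[
u_{k+1}=A_ku_k+(A_k'-A_k)u_k+w(z')1_{\{k=0\}},
\]
and \eqref{eq:B} gives $\|A_k'-A_k\|\le e^{-(\sigma-\eps)(n-k)}$ for $k<n$. By \eqref{eq:class}, applied at $T^nz$, the vector of $E_i(T^nz)$ that represents $c(z')$ is
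\[
A_{1\to n}\pi_iw(z')-\pi_iu_n+\sum_{k<n}A_{k+1\to n}\pi_i(A_k'-A_k)u_k=A_{1\to n}\pi_iw(z')+O(C(z')^2e^{\sigma n}).
\]
Here we used $2\sigma>\lambda+3\eps$. Finally $|w(z')-w(z)|=O(e^{-(\sigma-\eps)n})$ by Assumption \ref{ass1}. So replacing $w(z')$ by $w(z)$ costs $O(e^{(\lambda-\sigma+3\eps)n})=O(e^{\sigma n})$.
\end{proof}

\subsection{Pairs of Typical Orbits}

\begin{lemma}\label{lem:pairs}
There are positive numbers $C_0,\delta_0,\alpha_0$ with the following property. For every Borel set $\mathcal K\subset Z_0$ with $\PP(\mathcal K)>1-\alpha_0$ there are sequences $z_q,z_q'\in\mathcal K$ and modifications $(n_q,s_q)$ of $z_q$ such that
\begin{enumerate}
\item $n_q\to\infty$ and $C(z_q)\le C_0$;
\item the past of $z_q'$ lies in the modified plaque of $z_q$;
\item the displacements $b_q$ satisfy $\delta_0\le\dist(b_q,S(z_q))\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: changing the noise.} Let $q\in\N$, and cut $\R$ into intervals of length $1/q$. On each of them the non-atomic part of $\nu_j$ is zero or isomorphic to Lebesgue measure on an interval. Reflecting these intervals, we get a $\nu_j$-preserving involution $\iota$ that fixes the atoms and moves almost every other point by a non-zero amount at most $1/q$. Put $s=s(z)=\iota(\xi_0^j)-\xi_0^j$. Let $\mathcal I z$ be the orbit that has the same past and the same noise as $z$, except that $\xi_0$ is replaced by $\xi_0+se_j$. By \eqref{eq:markov}, $\mathcal I$ preserves $\PP$.

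\emph{Step 2: the stopping time.} The cocycle induced on $E/U$ has norm at most $Ce^{\lambda n+\eps|n|}$ for $n\in\Z$. Give $E/U$ the Lyapunov norm
\[
|v|_*^2=\sum_{n\in\Z}e^{-2\lambda n-4\eps|n|}\dist(A_{0\to n}v,U)^2 .
\]
In this norm one step expands every vector by a factor between $e^{\lambda-2\eps}$ and $e^{\lambda+2\eps}$. Let $a_n^*(z)$ be the Lyapunov norm of $A_{1\to n}\Pi w(z)$. Then
\begin{equation}\label{eq:lyap}
a_n(z)\le a_n^*(z)\le C(T^nz)^2a_n(z).
\end{equation}
For $\delta>0$ and $z\in\Gamma_*$ let $n(z)$ be the first $n$ with $|s|\,a_n^*(z)\ge\delta$. After a measurable choice of orthonormal bases, this is a time of the kind treated in Proposition \ref{prop:stop}, with $\ell=\log(\delta/|s|)$. That proposition therefore applies uniformly in $\delta$ and $q$.

Let $\Gamma_0$ be the set of $z\in\Gamma_*$ for which
\[
C(z)\le C_0,\qquad C(T^{n(z)}z)\le C_0,\qquad C_0^{-1}\le a_0^*(z)\le C_0,
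\]
and $\eta^-(z^-)$ contains the ball of radius $1/C_0$ around $z^-$. We fix $C_0$ so large that $\PP(\Gamma_0)\ge\frac34\PP(\Gamma_*)$ for all $\delta$ and $q$. Then we set
\[
R=C_0^{-10},\qquad t=\frac{R}{50\,C_0^2},\qquad \delta=\frac{t}{C_0}\,e^{-\lambda-2\eps},\qquad \delta_0=\frac{\delta}{C_0^2}.
\]
Below, $K$ denotes constants that depend only on $C_0$, and $q$ is large.

Uniformly on $\Gamma_0$ we have $n=n(z)\to\infty$ as $q\to\infty$, and $|s|\le Ke^{-(\lambda-2\eps)n}$. So $(n,s)$ is a modification of $T^nz$, and $|s|e^{\sigma n}\to0$. Its displacement is $b=sA_{1\to n}\pi_iw(z)$. Write $b=b_S+b_\perp$, with $b_S\in S(T^nz)$ and $b_\perp$ orthogonal to $S(T^nz)$. We have $\dist(b,U)=|s|a_n(z)$ and $\dist(b,U)\le|b_\perp|\le C_0\dist(b,U)$. Hence
\begin{equation}\label{eq:bperp}
\delta_0\le|b_\perp|\le t .
\end{equation}

\emph{Step 3: the shadowing orbits carry enough mass.} For $z\in\Gamma_0$ and $n=n(z)$ we define two subsets of $W^i(z^-)$ by truncation at time $0$. The set $O(z)$ comes from the part $|y|<t$ of the plaque of $T^nz$. The set $O'(z)$ comes from the part $|y|<10t$ of its modified plaque. Both lie within distance $e^{-\sigma n}$ of $z^-$, and hence in $\eta^-(z^-)$. We claim that
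\begin{equation}\label{eq:mass}
0<\mu^i_{z^-}(O(z))\le16\,\mu^i_{z^-}(O'(z)).
\end{equation}
Positivity follows from (M1). By Lemma \ref{lem:Omega}, the two masses are computed, up to a common factor, with $\rho\,\Phi^*\kappa$ and $\rho'\,\Phi'^*\kappa$, where $\kappa=\kappa_{T^nz}$. Since $\kappa$ is $S$-invariant, $\Phi'^*\kappa=(\Phi'+b_S)^*\kappa$. By Lemma \ref{lem:plaque} iv), the map $\Psi'=1-\pi_i+\Phi'+b_S$ is $C^1$-close to $\Psi-b_\perp$. So the ball of radius $2t$ contains $\Psi(\{|y|<t\})$ and is contained in $\Psi'(\{|y|<10t\})$. The densities and Jacobians lie in $[\frac12,2]$, and \eqref{eq:mass} follows from \eqref{eq:pullback}.

\emph{Step 4: the shadowing orbits do not pile up.} Let $\Gamma\subset\Gamma_0$ be measurable. For $\tilde z\in Z$ put
\[
\Gamma(\tilde z)=\{z\in\Gamma\cap\eta(\tilde z):\tilde z^-\in O'(z)\},\qquad \Gamma'=\{\mathcal I\tilde z:\Gamma(\tilde z)\ne\emptyset\}.
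\]
The set $\Gamma'$ is measurable by the projection theorem. We claim that
\begin{equation}\label{eq:transport}
\PP(\Gamma)\le K\,\PP(\Gamma').
\end{equation}
Fix an atom of $\eta$, with its conditional probability $m$. On this atom the noise, and hence $s$, is constant. Write $d_n(z,z')=\sup_{k\le n}e^{\sigma(n-k)}|x_k-x_k'|$, which increases with $n$. If $z\in\Gamma(\tilde z)$, then $d_{n(z)}(z,\mathcal I\tilde z)\le21C_0t$ by Lemma \ref{lem:plaque}.

Let $z_1,z_2\in\Gamma(\tilde z)$ have stopping times $n_1\le n_2$. Then $d_{n_1}(z_1,z_2)\le42C_0t\le R/C_0$. So the past of $T^{n_1}z_2$ lies in the plaque of $T^{n_1}z_1$. Lemma \ref{lem:compare}, for the trivial modification, gives
\[
\delta_0\le|s|\,a_{n_1}(z_1)\le K_0|s|\,a_{n_1}^*(z_2)+o(1)\le Ke^{-(\lambda-2\eps)(n_2-n_1)}+o(1)\qquad(q\to\infty).
\]
Thus the stopping time takes at most $K$ values on $\Gamma(\tilde z)$.

For each such value $n$, the corresponding points lie at time $n$ in a single plaque, with $|y|\le42C_0^2t$. They can therefore be divided into at most $K$ pieces of $d_n$-diameter less than $t/C_0$. If $z$ belongs to a piece, then the pasts of the whole piece lie in $O(z)$. So the integral of $1/m(O(z))$ over a piece is at most $1$, and
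\[
\int_{\Gamma(\tilde z)}\frac{\dx m(z)}{m(O(z))}\le K .
\]
By \eqref{eq:mass} and Fubini's theorem,
\[
m(\Gamma)\le16\int_\Gamma\frac{m(O'(z))}{m(O(z))}\,\dx m(z)=16\int\!\!\int_{\Gamma(\tilde z)}\frac{\dx m(z)}{m(O(z))}\,\dx m(\tilde z)\le K\,m\{\tilde z:\Gamma(\tilde z)\ne\emptyset\}.
\]
We integrate over the atoms and use that $\mathcal I$ preserves $\PP$. This gives \eqref{eq:transport}.

\emph{Step 5: both orbits are typical at the stopping time.} By \eqref{eq:transport} there is $c\in(0,\PP(\Gamma_*))$, independent of $q$, such that $\PP(\Gamma)\ge\frac12\PP(\Gamma_*)$ implies $\PP(\Gamma')\ge c$. By Proposition \ref{prop:stop} we can choose $C_1$ such that, for all $q$, the set
\[
B_1=\{z':C(z')>C_1\}\cup\{z'\in\Gamma_*:C(T^{n(z')}z')>C_1\}
\]
has measure less than $c/4$.

Let $z'=\mathcal I\tilde z\in Z_0\setminus B_1$, let $z\in\Gamma(\tilde z)$, and put $n=n(z)$. For large $q$, Lemma \ref{lem:compare} gives $K^{-1}\le|s|\,a_n(z')\le K$. In particular $z'\in\Gamma_*$. Since $\iota$ is an involution, $|s(z')|=|s|$. Also $C(T^nz')\le C_1e^{\eps|n-n(z')|}$. Now \eqref{eq:lyap} and the geometric growth of $a_n^*(z')$ imply
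\begin{equation}\label{eq:sync}
|n(z)-n(z')|\le k_1,
\end{equation}
where $k_1$ depends only on $C_0$ and $C_1$.

By Proposition \ref{prop:stop} once more, there is $\alpha_0$ with the following property. If $\PP(\mathcal K)>1-\alpha_0$, then for all $q$ the set
\[
B_2=\{z\in\Gamma_*:T^{n(z)+k}z\notin\mathcal K\text{ for some }|k|\le k_1\}
\]
has measure less than $c/4$. Take $\Gamma=\Gamma_0\setminus B_2$. Then $\PP(\Gamma')\ge c$, so there is $z'=\mathcal I\tilde z\in\Gamma'\cap Z_0$ outside $B_1\cup B_2$. Choose $z\in\Gamma(\tilde z)$. By \eqref{eq:sync}, both $z_q=T^{n(z)}z$ and $z_q'=T^{n(z)}z'$ lie in $\mathcal K$. Properties i) and ii) hold by construction, and iii) follows from \eqref{eq:bperp}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flat}}

For $l\ge0$ put
\[
C_{(l)}=C_0e^{\eps l},\qquad t_l=\tfrac12C_{(l)}^{-11},\qquad t_l'=\frac{t_l}{4C_{(l)}}.
\]
Restrict the measure $\mu^i$ of $(T^{-l}z)^-$ to the ball of radius $t_l$ around that point, normalize it, and map it to $X$ by the last position. Call the result $\omega_l(z)$.

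By Lusin's theorem there is a compact set $\mathcal K\subset Z_0$ with $\PP(\mathcal K)>1-\alpha_0$ on which the following objects depend continuously on $z$, for all $l\geq0$:
\begin{itemize}
\item the number $C(z)$, the operator $A_{0\to-l}\pi_i$, and the probability measure $\omega_l(z)$ in the weak topology;
\item at $T^{-l}z$, the projections $\Pi$ and $\pi_i$, an orthonormal basis of $E$, the space $S$, and the measure $\kappa$ in the vague topology;
\item if $C(z)\le C_0$, the maps $\Phi\in C^1$ and $\rho\in C^0$ of $T^{-l}z$ on the ball of radius $C_{(l)}^{-10}$, written in this basis.
\end{itemize}
Take the sequences of Lemma \ref{lem:pairs} and split $b_q=b_{q,S}+b_{q,\perp}$ as before. Along a subsequence, $z_q\to z\in\mathcal K$, $z_q'\to z'\in\mathcal K$ and $b_{q,\perp}\to b$. The vector $b\in E_i(z)$ is non-zero and orthogonal to $S(z)$. Since $n_q\to\infty$, the pasts $z^-$ and $z'^-$ have the same noise, and $d(z^-,z'^-)\le1$. We will show that $b\in S(z)$.

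Put $b^{(l)}=A_{0\to-l}b$, and take $l$ so large that $e^{-\sigma l}\le t_l/4$ and $|b^{(l)}|\le t_l'/10$. The pair $(n_q-l,s_q)$ is a modification of $T^{-l}z_q$, with displacement $A_{0\to-l}b_q$. Let $\rho_q',\Phi_q'$ be the corresponding maps, and let $\kappa_q=\kappa_{T^{-l}z_q}$. Let $\rho,\Phi,\kappa$ belong to $T^{-l}z$. We compute one limit in two ways.

First, $\kappa_q$ is invariant under $A_{0\to-l}b_{q,S}$. So Lemma \ref{lem:plaque} iv) and the choice of $\mathcal K$ give
\begin{equation}\label{eq:limit1}
\rho_q'\,\Phi_q'^*\kappa_q\longrightarrow\rho\,(\Phi-b^{(l)})^*\kappa\qquad\text{vaguely on }\{|y|<t_l'\}.
\end{equation}

Second, consider the ball of radius $t_l$ around the past of $T^{-l}z_q'$. By Lemma \ref{lem:plaque} it is contained in the modified plaque of $T^{-l}z_q$, and for large $q$ it contains the part $|y|<t_l'$ of that plaque. Before the modification, the two orbits have pasts on the same leaf. By (M2), (M3) and Lemma \ref{lem:Omega} ii), the image of $\omega_l(z_q')$ under
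\[
x\mapsto\Pi(T^{-l}z_q)\big(x-x_{-l}(z_q)\big)
\]
therefore agrees on $\{|y|<t_l'\}$ with $c_q\,\rho_q'\,\Phi_q'^*\kappa_q$, for some $c_q>0$. Since $z^-$ and $z'^-$ lie on the same leaf, the corresponding image of $\omega_l(z')$ agrees there with $c\,\rho\,\Phi^*\kappa$, for some $c>0$. The continuity of $\omega_l$ on $\mathcal K$ yields
\begin{equation}\label{eq:limit2}
c_q\,\rho_q'\,\Phi_q'^*\kappa_q\longrightarrow c\,\rho\,\Phi^*\kappa\qquad\text{vaguely on }\{|y|<t_l'\}.
\end{equation}

The limits in \eqref{eq:limit1} and \eqref{eq:limit2} are non-zero, because $0$ is in the support of $\kappa$. So they are proportional. By \eqref{eq:pullback}, the translate of $\kappa$ by $b^{(l)}$ is proportional to $\kappa$ on the ball of radius $t_l'/4$. Applying $A_{-l\to0}$, we see that the translate of $\kappa_z$ by $b$ is proportional to $\kappa_z$ on the ball of radius $t_l'e^{(\lambda-\eps)l}/(4C_0)$. This radius tends to infinity with $l$. The factor does not depend on $l$, since the balls are nested and have positive measure. Hence $b\in S(z)$, which is a contradiction. So $S=E_i$, and the induction is complete. \qed

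\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $r\ge1$ and take $i=r$. By Theorem \ref{thm:flat} and Lemma \ref{lem:Omega}, the measure $\mu^r_{z^-}$ is a multiple of $\Omega_z=\Omega_z[\Leb]$, which equals $\rho\,\dx y$ on the plaque. This is statement ii).

Let $N\subset X$ be a Borel set of zero $(\dim E^u)$-dimensional Hausdorff measure. The map $y\mapsto v_0(y)$ is bi-Lipschitz. So almost every point of an atom of $\eta^r$ has a neighbourhood in its leaf in which $\{x_0\in N\}$ is null for the conditional measure. The leaf is separable, so $\mu(N)=0$. This is statement iii).

It remains to compute the entropy. Write $\Sigma=\sum_{i\le r}m_i\lambda_i$.

\subsection{Estimate of the Entropy from Below}

For $r=0$ there is nothing to prove. Otherwise we follow \cite{LS}. Let $\eta=\eta^r$, and let $\mathcal F$ be the $T$-invariant $\sigma$-algebra generated by the whole noise. The partitions of $Z$ according to $x_0$ generate the $\sigma$-algebra of $Z$ under $T$, together with $\mathcal F$. Moreover, conditioning on $\mathcal F$ instead of the future noise can only decrease entropy. So $h_\mu$ is at least the relative entropy $h(T\,|\,\mathcal F)$.

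Let $\beta$ be a finite partition coarser than $\eta$. Both $\mathcal F$ and the partitions $T^n\beta$, $n\ge1$, are coarser than $T\eta$. Hence
\[
h(T\,|\,\mathcal F)\ge H\Big(\beta\,\Big|\bigvee_{n\ge1}T^n\beta\vee\mathcal F\Big)\ge H(\beta\,|\,T\eta).
\]
Letting $\beta$ increase to $\eta$, we get $h_\mu\ge H(\eta\,|\,T\eta)$.

Put $V(z)=\Omega_z(\eta^-(z^-))\in(0,\infty)$ and $J^u(z)=|\det A_0|_{E^u}|$. The measures $\Omega_{Tz}$ and $\Omega_z$ are proportional. Comparing their densities at the base point gives $\Omega_{Tz}=J^u(z)\,\Omega_z$. So the conditional information of $\eta$ given $T\eta$, evaluated at $Tz$, is
\[
\log J^u(z)+\log V(z)-\log V(Tz).
\]
This function is non-negative, so its ergodic averages converge almost surely to its integral $H(\eta\,|\,T\eta)$. By Theorem \ref{thm:met} they converge in probability to $\Sigma$. Hence $h_\mu\ge\Sigma$.

\subsection{Estimate of the Entropy from Above}

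Ruelle's inequality is proved in \cite{Bi} for random diffeomorphisms of $\R^d$, and in \cite{LiS} for systems with an invariant random compact set. Neither covers our setting. We therefore give a proof by counting orbits, in the manner of \cite{Ka}. It does not use Assumption \ref{ass3}.

Let $\theta>0$ be small, and let $N$ be large, depending on $\theta$. Take $C$ from Theorem \ref{thm:met} with $\eps=\theta^2$, dominating one of the $M_j$. Put $a=\lambda_1+1$ and $c=3a+2$. We cut an orbit into consecutive blocks, the block that starts at $z$ having length
\[
l(z)=\lceil N+\theta^{-1}\log C(z)\rceil .
\]
Then $C(z)\le e^{\theta l(z)}$ and $l(T^kz)\le l(z)+\theta k+1$.

Fix the future noise. Consider a set of orbits with this noise and a common block length $l$, whose initial points form a set of diameter at most $\delta=e^{-cl}$. Choose one of them, $z$, and let $v_k$ be the difference between the positions of another one and those of $z$. For $0\le k\le k'\le l$ we have $\|A_{k\to k'}\|\le e^{al}$ and $C(T^kz)\le e^{2\theta l}$. By induction on $k\le l$,
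\[
|v_k|\le2e^{al}\delta\le e^{-N},\qquad |v_k-A_{0\to k}v_0|\le4l\,e^{(3a+2\theta)l}\delta^2\le e^{-l}\delta .
\]
The component of $A_{0\to l}v_0$ in $F$ has norm at most $e^{(\theta-\chi)l}\delta$. Its component in $E_i$ has norm at most $e^{(\lambda_i+2\theta)l}\delta$. The next block length $l'$ takes at most $2l$ values and satisfies $e^{-cl'}\ge e^{-2c\theta l}\delta$. For small $\theta$, this is much larger than the $F$-component and the error $e^{-l}\delta$.

We now cover the balls in $E_1,\dots,E_{r+1}$ by smaller ones. Our set of orbits splits into at most $e^{(\Sigma+K\theta)l}$ subsets, each with a common $l'$ and with diameter at most $e^{-cl'}$ at time $l$. The constant $K$ depends only on the $\lambda_i$ and $m_i$.

Choose a compact set $X'\subset X$ and a number $l_0$ such that $Z'=\{x_0\in X',\ l(z)\le l_0\}$ has measure greater than $1-\theta$. Split $Z'$ into finitely many sets of the kind just considered, and repeat the subdivision until time $n$ is passed. The last block ends by time $(1+\theta)n+l_0+1$. For every future noise, the orbits in $Z'$ thus fall into at most
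\[
K'e^{(\Sigma+K\theta)(1+\theta)n}
\]
classes, with $K'$ independent of $n$ and of the noise. Each class stays within $e^{-N}$ of one reference orbit until time $n$.

Let $\mathcal A$ be a finite partition whose elements have $\mu$-null boundaries. Such partitions suffice, because $h_\mu(\mathcal A')\le h_\mu(\mathcal A)+H_\mu(\mathcal A'|\mathcal A)$. Let $\zeta_k$ be a blank symbol if the closed ball of radius $e^{-N}$ around $x_k$ lies in one element of $\mathcal A$. Otherwise let $\zeta_k$ be the element that contains $x_k$. On $Z'$, the class and the symbols $\zeta_0,\dots,\zeta_{n-1}$ determine the element of $\mathcal A_0^{n-1}$. Hence
\[
h_\mu(\mathcal A)\le(1+\theta)(\Sigma+K\theta)+H(\zeta_0)+\theta\log\#\mathcal A .
\]
As $N\to\infty$ we have $H(\zeta_0)\to0$. Letting $\theta\to0$ afterwards gives $h_\mu\le\Sigma$. This completes the proof of Theorem \ref{thm:main}. \qed

\section{Applications}\label{sec:applications}

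\subsection{Random Maps of $\R^d$}

\begin{corollary}\label{cor:additive}
Let $x_{n+1}=g_n(x_n)+\xi_n$. Here the $g_n$ are independent and identically distributed $C^2$ maps of $\R^d$, possibly all equal to one fixed map. The $\xi_n$ are independent, identically distributed and independent of the $g_n$. Suppose that the coordinates of $\xi_0$ are independent and that none has a purely atomic law. Let $\mu$ be an ergodic invariant probability measure with
\[
\mathbf E\int\log^+\sup_{|y-x|\le1}\big(\|Dg_0(y)\|+\|D^2g_0(y)\|\big)\,\dx\mu(x)<\infty .
\]
Then the conclusions of Theorem \ref{thm:main} hold. If all $d$ exponents are positive, then $\mu$ is absolutely continuous.
\end{corollary}

\begin{proof}
Take for $\Xi_0$ the space of $C^2$ maps. With positive probability no coordinate of $\xi_{-1}$ is an atom. In that case the vectors $w_j$ form the standard basis.
\end{proof}

Theorem \ref{thm:main} also applies to maps of a closed manifold, and so the corollary holds on the torus. Indeed, one can embed the manifold in a Euclidean space and precompose the maps with a smooth retraction of a tubular neighbourhood. This only adds exponents equal to $-\infty$.

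For analytic systems a single scalar noise can be enough.

\begin{corollary}
Let $f:\R^k\times\R^d\to\R^d$ be real analytic, and let $\nu$ be a product of $k$ non-atomic laws. Suppose that for every $x$ there is $n$ such that the set of all points $f_{\xi_{n-1}}\circ\dots\circ f_{\xi_0}(x)$, with $\xi_0,\dots,\xi_{n-1}\in\R^k$, has an interior point. Then the conclusions of Theorem \ref{thm:main} hold for every ergodic invariant measure that satisfies Assumption \ref{ass1}.
\end{corollary}

\begin{proof}
Fix $x_0=x$. By Sard's theorem, some $d\times d$ minor of the derivative of $x_n$ with respect to $(\xi_0,\dots,\xi_{n-1})$ is a non-zero analytic function. The zero set of such a function is null for every product of non-atomic measures, by Fubini's theorem and induction on the number of variables. The columns of the derivative are the vectors $A_{l+1\to n}w_j(\xi_l,x_l)$. So Assumption \ref{ass3} holds.
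\end{proof}

\subsection{The Navier--Stokes Equations}

Consider the vorticity equation on the torus $\R^2/2\pi\Z^2$,
\[
\partial_tu+B(u,u)=\varkappa\Delta u+F+\zeta(t),\qquad B(u,v)=\nabla^\perp\Delta^{-1}u\cdot\nabla v .
\]
The viscosity $\varkappa>0$ is arbitrary, and $F$ is a smooth force of mean zero. Let $X$ be the space of square integrable functions of mean zero. Let the $\xi^j\in[-1,1]$, $j\in\N$, be independent with arbitrary non-atomic laws. Let $b_j\ne0$ with $\sum|b_j|<\infty$. On each unit time interval we apply an independent copy of one of the following forces, and $f_\xi$ is the time-one map.

\begin{itemize}
\item[(a)] \emph{Kicks.} Here $\zeta=0$, and $\sum_jb_j\xi^j\phi_j$ is added to $u$ at the end of the interval, where $(\phi_j)$ is an orthonormal basis of $X$.
\item[(b)] \emph{Four modes.} Let $\phi_1,\dots,\phi_4$ be $\cos x_1$, $\sin x_1$, $\cos(x_1+x_2)$ and $\sin(x_1+x_2)$, and let
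\[
\zeta(t)=\sum_jb_j\,\xi^j\,1_{[t_j,1]}(t)\,\phi_{k(j)} .
\]
The times $t_j\in(0,1)$ are distinct, and $\{t_j:k(j)=k\}$ is dense for each $k\in\{1,\dots,4\}$.
\end{itemize}

\begin{theorem}
In both cases every ergodic invariant measure satisfies Pesin's formula. If its top Lyapunov exponent is positive, then it has positive entropy and the SRB property.
\end{theorem}

\begin{proof}
We use the following standard facts (see \cite{KuS,KNS}). The time-one map is $C^2$ in the initial value and the force, with derivatives that are bounded on bounded sets. Its derivative in the initial value is compact. Invariant measures exist and have bounded support. So Assumptions \ref{ass1} and \ref{ass2} hold. In case (a) we have $w_j=b_j\phi_j$, and Assumption \ref{ass3} is clear.

In case (b) we adapt the observability argument of Kuksin, Nersesyan and Shirikyan \cite{KNS}. Almost surely all $\xi^j$ are non-zero. Let $\psi\in X$ be orthogonal to all $w_j$, and let $\psi(t)$ solve the adjoint of the linearized equation with $\psi(1)=\psi$. Then
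\[
0=\langle\psi,w_j\rangle=b_j\int_{t_j}^1\langle\psi(t),\phi_{k(j)}\rangle\,\dx t\qquad\text{for all }j .
\]
Let $\mathcal G$ be the space of trigonometric polynomials $g$ of mean zero with $\langle\psi(t),g\rangle=0$ for all $t\in(0,1)$. By the density of the $t_j$, it contains $\phi_1,\dots,\phi_4$.

Write $\tilde B(u,v)=B(u,v)+B(v,u)$. For $g\in\mathcal G$, differentiation in time gives
\[
\langle\psi(t),\varkappa\Delta g-\tilde B(u(t),g)\rangle=0 .
\]
On $(0,1)$, the functions $\psi(t)$ and $u(t)-\int_0^t\zeta$ are $C^1$ with values in every Sobolev space. So the two one-sided derivatives of the left-hand side at $t_j$ differ by $b_j\xi^j\langle\psi(t_j),\tilde B(\phi_{k(j)},g)\rangle$, and this number must vanish. By density, $\tilde B(\phi_k,g)\in\mathcal G$ for $k=1,\dots,4$.

The smallest space that contains these four modes and is stable under the maps $\tilde B(\phi_k,\cdot)$ is dense in $X$ \cite{HM}. So $\psi=0$. Hence the $w_j$ span a dense subspace, and Theorem \ref{thm:main} applies.
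\end{proof}

The theorem makes no claim about the sign of the top exponent or about the uniqueness of the invariant measure.

\end{document}
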